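\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Rpunct}{\R^n\setminus\{0\}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\tr}{tr}

\title[Stable solutions without a sign condition]{Regularity of stable solutions to $-\Delta_p u=f(u)$ without a sign condition on $f$}
\author{Claude}
\date{Autonomous unpublished manuscript}
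\subjclass[2020]{35B65, 35B35, 35J61, 35J92}

\begin{document}

\begin{abstract}
We prove an interior H\"older estimate for stable solutions of $-\Delta_pu=f(u)$ that holds for every $f\in C^1(\R)$, with constants independent of $f$. For $p=2$ it is valid in the optimal range of dimensions $n\le9$. This range was previously known for $f\ge0$, while nonlinearities of arbitrary sign had been treated for $n\le5$. For $p>2$ we reach the optimal range $n<p+\frac{4p}{p-1}$, and for $1<p<2$ the range $n\le5p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an exponent $1<p<\infty$, an open set $\Omega\subset\R^n$, and a function $f\in C^1(\R)$ with primitive $F$. The critical points of the energy $\int_\Omega\frac1p|\nabla u|^p-F(u)$ satisfy
\begin{equation}\label{eq:main}
 -\Delta_pu\coloneqq-\divg\left(|\nabla u|^{p-2}\nabla u\right)=f(u)\quad\text{in }\Omega.
\end{equation}
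By a \emph{solution} we always mean a weak solution of class $C^1$. This covers all locally bounded weak solutions \cite{DiB,Tol}. On the open set $\Reg\coloneqq\{\nabla u\neq0\}$ we write $\nu\coloneqq\nabla u/|\nabla u|$. A solution is called \emph{stable}\footnote{The usual definitions, such as those in \cite{CFRS,CMS}, admit more test functions. A solution that is stable in their sense is therefore stable in ours.} if
\begin{equation}\label{eq:stable}
 Q(\xi)\coloneqq\int_{\Reg}|\nabla u|^{p-2}\left(|\nabla\xi|^2+(p-2)(\nu\cdot\nabla\xi)^2\right)-f'(u)\xi^2\ \ge\ 0
\end{equation}
for all Lipschitz functions $\xi$ with compact support in $\Reg$. Local minimizers of the energy have this property.

In large dimensions stability gives no bound on $u$. The function $-p\log|x|$ satisfies \eqref{eq:main} with $f(u)=p^{p-1}(n-p)e^u$. If
\begin{equation}\label{eq:threshold}
 n\ge p+\frac{4p}{p-1},
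\end{equation}
then it is a limit of bounded stable solutions whose norms in $W^{1,p}(B_1)$ stay bounded \cite{JL,GPP}. For $p=2$ condition \eqref{eq:threshold} reads $n\ge10$. The basic question of the subject, which goes back to Brezis \cite{Brezis}, is whether stable solutions obey a priori bounds in all the remaining dimensions, for general $f$.

For radial solutions the answer is positive for every $f$, by Cabr\'e--Capella \cite{CC} and Cabr\'e--Capella--Sanch\'on \cite{CCS}. Without symmetry, Cabr\'e \cite{Cabre10} treated $p=2$ and $n\le4$, again for arbitrary $f$. The optimal dimension $n\le9$ was reached by Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} under the assumption $f\ge0$. Under the same assumption, Cabr\'e, Miraglio, and Sanch\'on \cite{CMS} obtained the optimal range for $p>2$, and the range $n<5p$ for $1<p<2$.

The sign of $f$ plays a structural role in \cite{CFRS,CMS}. It makes $u$ superharmonic or $p$-superharmonic. This provides compactness, and it forces $0$-homogeneous limits to be constant. For nonlinearities that change sign, the best result known to us is that of Peng, Zhang, and Zhou \cite{PZZ}, who proved an interior H\"older estimate for $p=2$ and $n\le5$. The dimensions $6\le n\le9$ were left open; see also the survey \cite{CabreSurvey}.

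In this paper we settle these dimensions, and we remove the sign condition for all other exponents $p$ as well.

\begin{theorem}\label{th:main}
Let $1<p<\infty$ and assume that
\begin{equation}\label{eq:range}
 n<p+\frac{4p}{p-1}\quad\text{if }p\ge2,\qquad\qquad n\le5p\quad\text{if }1<p<2.
\end{equation}
Then there are $\alpha\in(0,1)$ and $C>0$, depending only on $n$ and $p$, such that for every $f\in C^1(\R)$ and every stable solution $u$ of \eqref{eq:main} in $B_1\subset\R^n$,
\begin{equation}\label{eq:estimate}
 [u]_{C^{0,\alpha}(B_{1/2})}\le C\|\nabla u\|_{L^p(B_1)}.
\end{equation}
In particular, $\|u\|_{L^\infty(B_{1/2})}\le C\|u\|_{W^{1,p}(B_1)}$.
\end{theorem}

By the example above, the range \eqref{eq:range} is optimal for all $p\ge2$. For $1<p<2$ we do not reach the threshold \eqref{eq:threshold}. The constants $\alpha$ and $C$ come from a compactness argument and are not explicit. When $f\ge0$, the right-hand side of \eqref{eq:estimate} can be replaced by $C\|u\|_{L^1(B_1)}$, see \cite{CFRS}. For general $f$ even $C\|u\|_{L^\infty(B_1)}$ would not do, as the stable solutions $\tanh(x_1/\varepsilon)$ of the Allen--Cahn equation show.

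Applying \eqref{eq:estimate} to $u(R\,\cdot)$ and letting $R\to\infty$, we get a Liouville theorem.

\begin{corollary}
Assume \eqref{eq:range}, and let $u$ be a stable solution of \eqref{eq:main} in $\R^n$ for some $f\in C^1(\R)$. If $\liminf_{R\to\infty}R^{p-n-p\alpha}\int_{B_R}|\nabla u|^p=0$, then $u$ is constant.
\end{corollary}

Our method has a parallel in the regularity theory of $p$-harmonic maps into spheres. There one excludes homogeneous blow-ups by combining a stability inequality with a Bochner inequality, following Schoen--Uhlenbeck \cite{SU}. Mazowiecka, Mi\'skiewicz, and Tokarczuk \cite{MMT}, building on \cite{MM,GMM}, carry this out with two devices. They keep the power of $|\nabla u|$ in the weight as a free parameter, and they estimate $\nabla|\nabla u|$ and the $\infty$-Laplacian together, in one mixed Kato--Cauchy--Schwarz inequality. Analogues of both devices appear below, where they remove $f$ from the problem.

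The two stability inequalities in Section~\ref{s:stability} are known, and so is the strategy of deducing a Morrey estimate from the second of them \cite{CFRS,CMS}. The main new step is the compactness result of Section~\ref{s:tangent}, which takes the place of superharmonicity.

\section{Outline of the Proof}\label{s:outline}

We start with notation. Let $p'=\frac p{p-1}$, and on $\Reg$ put
\[
 \mu\coloneqq|\nabla u|^p,\qquad \Pi\coloneqq I-\nu\otimes\nu,\qquad A\coloneqq\Pi(\nabla\nu)\Pi,\qquad H\coloneqq\divg\nu,\qquad k\coloneqq(\nu\cdot\nabla)\nu.
\]
Thus $A$ is the second fundamental form of the level sets of $u$, and $H=\tr A$. We have $k\perp\nu$ and $|\nabla\nu|^2=|A|^2+|k|^2$. With $\Delta_\infty u\coloneqq\nabla^2u(\nu,\nu)$,
\begin{equation}\label{eq:decomposition}
\begin{split}
 \nabla^2u&=|\nabla u|\left(A+k\otimes\nu+\nu\otimes k\right)+(\Delta_\infty u)\,\nu\otimes\nu,\\
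 \nabla|\nabla u|&=|\nabla u|\,k+(\Delta_\infty u)\,\nu.
\end{split}
\end{equation}
For $z\in\R^n$ we write $|z|_\nu^2\coloneqq|z|^2+(p-2)(z\cdot\nu)^2$, which is comparable to $|z|^2$. Quantities defined only on $\Reg$ are extended by zero to $\Omega$.

The Bochner inequality of \cite{MMT} is built on the family of quadratic forms
\[
 \K_\gamma\coloneqq|\nabla^2u|^2+(p-2+2\gamma)\big|\nabla|\nabla u|\big|^2+2\gamma(p-2)|\Delta_\infty u|^2 .
\]
For a scalar function, \eqref{eq:decomposition} gives
\begin{equation}\label{eq:Kgamma}
 \K_\gamma=|\nabla u|^2\left(|A|^2+(p+2\gamma)|k|^2\right)+(p-1)(1+2\gamma)|\Delta_\infty u|^2.
\end{equation}
Two values of $\gamma$ matter to us. Stability bounds the integral of $|\nabla u|^{p-2}\K_{-1/2}$, independently of $f$. The Bochner identity that excludes homogeneous blow-ups involves $|\nabla u|^{p-2}\K_0$. The two forms differ essentially in the term $|\Delta_\infty u|^2$, which is absent for $\gamma=-\frac12$.

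Our goal is to prove that the scaled energy
\[
 \Phi(r)\coloneqq r^{p-n}\int_{B_r}|\nabla u|^p
\]
decays like a positive power of $r$. If it does not, then stability produces a sequence of solutions $u_j$, each with its own nonlinearity, whose energy densities converge to a nonzero homogeneous measure and whose radial derivatives tend to zero.

The difficulty is that \emph{nothing controls $\Delta_\infty u_j$}. A priori, the gradients $\nabla u_j$ may concentrate on thin layers and may reverse their direction arbitrarily often. For this reason we do not study the limit of $u_j$. We work with the matrices $|\nabla u_j|^{p/2}\nu_j\otimes\nu_j$, and we show that they converge to an object of the following kind.

\begin{definition}\label{def:tangent}
A \emph{tangent field} is a map $T\in W^{1,2}_\loc(\Rpunct,\R^{n\times n})$, with values in symmetric positive semidefinite matrices of rank at most one, such that for $\sigma\coloneqq\tr T$:
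\begin{enumerate}
 \item[(T1)] $\sigma$ is homogeneous of degree $-\frac p2$, and $T(x)x=0$ for a.e.\ $x$;
 \item[(T2)] $\divg(\sigma T)=\frac1p\nabla\sigma^2$;
 \item[(T3)] for each $e\in\R^n$, the $1$-form $\tau$ dual to $Te$ satisfies $\tau\wedge d\tau=0$.
\end{enumerate}
\end{definition}

One can think of $T$ as encoding the gradient of a $0$-homogeneous $p$-harmonic function, known only locally and up to sign. The Bochner inequality of Section~\ref{s:bochner} shows that tangent fields vanish when $n\ge3$, and this gives the desired contradiction.

To obtain the convergence, we use that the divergence of $|\nabla u|^w\,\Pi$ is controlled by $\K_{-1/2}$ for \emph{every} exponent $w$. This is the mixed inequality of Section~\ref{s:mixed}. Three exponents are needed:
\begin{itemize}
 \item $w=p$ gives compactness of the function $P\coloneqq|\nabla u|^p+p'F(u)$;
 \item $w=1$, compared with $w=p$, shows that the term $F(u_j)$ disappears in the limit;
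 \item $w=\frac p2$ yields the Sobolev regularity of $T$.
\end{itemize}

We close this section with a standard lemma that lets us ignore the critical set of $u$. Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and set $\chi_\delta\coloneqq\chi(|\nabla u|/\delta)$. Let $M\coloneqq|\nabla u|^{p-2}(I+(p-2)\nu\otimes\nu)$.

\begin{lemma}\label{le:second}
Let $u$ be a solution of \eqref{eq:main}. Then $u\in C^2(\Reg)$, and in the weak sense
\begin{equation}\label{eq:linearized}
 \divg(M\nabla\partial_iu)+f'(u)\partial_iu=0\quad\text{in }\Reg.
\end{equation}
Moreover, $|\nabla u|^{p-2}|\nabla^2u|^2\in L^1_\loc(\Omega)$, and $\mu|\nabla\chi_\delta|^2\to0$ in $L^1_\loc(\Omega)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
By \cite{DiB,Tol}, $\nabla u$ is locally H\"older continuous. The equation is locally uniformly elliptic on $\Reg$, so $u\in C^2(\Reg)$ by Schauder theory. Differentiating \eqref{eq:main} gives \eqref{eq:linearized}.

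Take $\eta\in C_c^\infty(\Omega)$, test \eqref{eq:linearized} with $\chi_\delta\eta^2\partial_iu$, and sum over $i$. The term containing $\nabla\chi_\delta$ is nonnegative because $\chi'\ge0$, so it can be dropped. Young's inequality then gives
\[
 \int\chi_\delta\eta^2|\nabla u|^{p-2}|\nabla^2u|^2\le C\int|\nabla u|^p|\nabla\eta|^2+|f'(u)||\nabla u|^2\eta^2,
\]
and we let $\delta\to0$. Finally, $\mu|\nabla\chi_\delta|^2$ is bounded by $C|\nabla u|^{p-2}|\nabla^2u|^2$ and vanishes outside $\{\delta<|\nabla u|<2\delta\}$.
\end{proof}

\section{Mixed Kato--Cauchy--Schwarz Inequality}\label{s:mixed}

Throughout this section $u$ is a solution of \eqref{eq:main}. We set
\[
 G\coloneqq|\nabla u|^{-2}\K_{-1/2}=|A|^2+(p-1)|k|^2,
 \qquad
 Z_w\coloneqq(w-1)k-H\nu\quad(w\in\R).
\]
Note that $G$ is comparable to $|\nabla\nu|^2$, and that $\mu G\in L^1_\loc(\Omega)$ by Lemma~\ref{le:second}. In terms of $u$,
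\[
 |\nabla u|Z_w=(w-1)\nabla|\nabla u|-\left(\Delta u+(w-2)\Delta_\infty u\right)\nu .
\]
None of the three terms on the right is bounded by $\K_{-1/2}^{1/2}$, but their combination is.

\begin{lemma}[Mixed Kato--Cauchy--Schwarz Inequality]\label{le:mixed}
For every $w\in\R$, at all points of $\Reg$,
\begin{equation}\label{eq:mixed}
 |Z_w|^2\le C_w\,G,\qquad C_w\coloneqq\max\left\{n-1,\frac{(w-1)^2}{p-1}\right\}.
\end{equation}
\end{lemma}

\begin{proof}
Since $k\perp\nu$, we have $|Z_w|^2=(w-1)^2|k|^2+H^2$. Since $A$ acts on a space of dimension $n-1$, we have $H^2\le(n-1)|A|^2$.
\end{proof}

The fields $Z_w$ enter through the following identities. The divergence of a matrix is taken row by row.

\begin{lemma}\label{le:identities}
The following hold in the sense of distributions in $\Omega$.
\begin{enumerate}
 \item[(a)] For $w\ge\frac p2$, we have $\divg(|\nabla u|^w\,\Pi)=|\nabla u|^wZ_w$.
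 \item[(b)] The function $P=\mu+p'F(u)$ belongs to $W^{1,1}_\loc(\Omega)$, and
 \begin{equation}\label{eq:P}
  \nabla P=p'\mu Z_p=p'\divg(\mu\,\Pi).
 \end{equation}
 \item[(c)] Let $g\colon\R\to[0,\infty)$ be locally Lipschitz. Put $\Theta\coloneqq\min\{g(u)|\nabla u|,\,2\mu\}$ and $E\coloneqq\{2\mu<g(u)|\nabla u|\}$. Then
 \begin{equation}\label{eq:Theta}
  \divg(\Theta\,\Pi)=-\Theta H\nu+2(p-1)\mu k\,\mathbf 1_E .
 \end{equation}
 \item[(d)] For a unit vector $e$, the $1$-form $\tau$ dual to $\mu^{1/2}(e\cdot\nu)\nu$ satisfies $|d\tau|^2\le C(n,p)\,\mu G$ and $\tau\wedge d\tau=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first compute on $\Reg$. There $\divg\Pi=-k-H\nu$, so every locally Lipschitz function $h$ satisfies
\[
 \divg(h\,\Pi)=\Pi\nabla h-hk-hH\nu\quad\text{a.e.}
\]
By \eqref{eq:decomposition}, $\Pi\nabla|\nabla u|=|\nabla u|k$. Also $\Pi\nabla(g(u))=0$ a.e. Hence
\[
 \divg\left(g(u)|\nabla u|^w\,\Pi\right)=g(u)|\nabla u|^wZ_w .
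\]
Taking $g=1$ gives (a). For (c), the gradient of $\Theta$ agrees a.e.\ with that of $2\mu$ on $E$, and with that of $g(u)|\nabla u|$ off $E$. So we use the last formula with $w=p$ on $E$, and with $w=1$ off $E$.

For (b), equation \eqref{eq:main} reads $-f(u)=|\nabla u|^{p-2}\left((p-1)\Delta_\infty u+|\nabla u|H\right)$. Therefore
\[
 \nabla P=p\mu k+p|\nabla u|^{p-1}(\Delta_\infty u)\nu+p'f(u)|\nabla u|\nu=p\mu k-p'\mu H\nu=p'\mu Z_p .
\]

For (d), write $\tau=|\nabla u|^{\frac p2-1}(e\cdot\nu)\,du$. This form is a multiple of an exact form, so $\tau\wedge d\tau=0$. Identifying vectors with $1$-forms, we also have
\[
 d\tau=\mu^{1/2}\left(\left(\tfrac p2-1\right)(e\cdot\nu)k+\nabla(e\cdot\nu)\right)\wedge\nu,
\]
which gives the bound.

It remains to cross the critical set. Let $Y$ be any of the fields $|\nabla u|^w\Pi$, $\Theta\Pi$, $\mu$, $\tau$. On compact subsets of $\Omega$ we have $|Y|\le C\mu^{1/2}$. Thus $\chi_\delta Y\to Y$ and $|Y||\nabla\chi_\delta|\to0$ in $L^1_\loc(\Omega)$, by Lemma~\ref{le:second}. By the same lemma, the derivatives of $Y$ used above are locally integrable in $\Omega$. So they are distributional derivatives in $\Omega$. Finally, $F(u)$ is of class $C^1$ and its gradient vanishes off $\Reg$.
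\end{proof}

\section{Bochner Inequality}\label{s:bochner}

We now apply Bochner's method to tangent fields. Since these are only of class $W^{1,2}$ and have no preferred orientation, we integrate by parts with the matrix $T$ itself.

\begin{theorem}[Bochner Inequality]\label{th:bochner}
If $T$ is a tangent field in $\R^n$ and $\sigma=\tr T$, then
\[
 (n-2)\int_{\Sph^{n-1}}\sigma^2\le0 .
\]
In particular, $T=0$ if $n\ge3$.
\end{theorem}

\begin{proof}
On $\{\sigma=0\}$ we have $\nabla T=0$ a.e., so this set contributes nothing to the integrals below.

Let $x_0\in\{\sigma>0\}$ be a point at which $T$ is approximately differentiable, with approximate differential equal to the weak one. Almost every point of $\{\sigma>0\}$ is of this kind. Write $T(x_0)=\sigma(x_0)\,\nu_0\otimes\nu_0$ with $|\nu_0|=1$, and put $\nu\coloneqq T\nu_0/|T\nu_0|$. This unit field is approximately differentiable at $x_0$, and $T=\sigma\,\nu\otimes\nu$ wherever $T\nu_0\ne0$. We can therefore compute at $x_0$ by the usual rules. We define $\Pi,A,H,k$ from $\nu$ as in Section~\ref{s:outline}, so that $\nabla\nu=A+k\otimes\nu$ and $H=\tr A$. The quantities $|A|^2$, $k$, and $H\nu$ do not depend on the sign of $\nu_0$.

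Let us express the conditions of Definition~\ref{def:tangent} in these terms. Differentiating $x\cdot\nu=0$ in the direction $\nu$ gives
\begin{equation}\label{eq:kx}
 k\cdot x=-1,\qquad\text{and hence}\qquad|k|^2\ge|x|^{-2}.
\end{equation}
Condition (T2) reads $(2\partial_\nu\sigma+\sigma H)\nu+\sigma k=\frac2p\nabla\sigma$. Its tangential and normal parts are
\begin{equation}\label{eq:structure}
 2\,\Pi\nabla\sigma=p\sigma k,\qquad 2\,\partial_\nu\sigma=-p'\sigma H .
\end{equation}
Condition (T3) gives $\sigma^2(e\cdot\nu)^2\,\nu\wedge d\nu=0$ for all $e$ in a basis of $\R^n$. Thus $\nu\wedge d\nu=0$, which means that $A$ is symmetric.

With summation over repeated indices, set
\[
 V_i\coloneqq T_{jl}\,\partial_jT_{il}-T_{il}\,\partial_jT_{jl},\qquad
 N\coloneqq\partial_iT_{jl}\,\partial_jT_{il}-|\divg T|^2 .
\]
The identity $\divg V=N$ holds for smooth matrix fields. By approximation, it holds in the sense of distributions for $T\in W^{1,2}_\loc$. Substituting $T=\sigma\,\nu\otimes\nu$, we find
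\[
 V=\sigma^2(k-H\nu),\qquad
 N=\sigma^2\left(\tr(A^2)-H^2\right)+2\sigma\,\nabla\sigma\cdot k-2\sigma H\,\partial_\nu\sigma .
\]
By \eqref{eq:structure}, the symmetry of $A$, and \eqref{eq:kx},
\begin{equation}\label{eq:N}
 N=\sigma^2\left(|A|^2+p|k|^2+\frac{H^2}{p-1}\right)\ge\frac{p\,\sigma^2}{|x|^2},
 \qquad V\cdot x=-\sigma^2 .
\end{equation}
For a $p$-harmonic function, this expression for $N$ is $|\nabla u|^{p-2}\K_0$; compare \eqref{eq:Kgamma}.

Let $0\le\zeta\in C_c^\infty((0,\infty))$, $\zeta\not\equiv0$. Testing $\divg V=N$ with $\zeta(|x|)$ and using \eqref{eq:N}, we get
\[
 p\int\frac{\sigma^2\zeta(|x|)}{|x|^2}\dif x\le\int\frac{\sigma^2\zeta'(|x|)}{|x|}\dif x .
\]
Since $\sigma^2$ is homogeneous of degree $-p$, an integration by parts in $r$ turns this into
\[
 p\int_{\Sph^{n-1}}\sigma^2\int_0^\infty\zeta\,r^{n-p-3}\dif r
 \le(p+2-n)\int_{\Sph^{n-1}}\sigma^2\int_0^\infty\zeta\,r^{n-p-3}\dif r .
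\]
This is the claim.
\end{proof}

\section{Stability Inequalities}\label{s:stability}

The first inequality below is due to Sternberg--Zumbrun \cite{SZ} for $p=2$, and to Farina--Sciunzi--Valdinoci \cite{FSV} in general. The second is from \cite{CFRS,CMS}. We give the proofs, to make it clear that they need neither a sign of $f$ nor test functions that meet the critical set.

For later use, note that
\begin{equation}\label{eq:tangdiv}
 \Pi:\nabla(\psi x)=(n-1)\psi+x\cdot\nabla\psi-(x\cdot\nu)\,\partial_\nu\psi .
\end{equation}

\begin{theorem}[Stability Inequalities]\label{th:stability}
Let $u$ be a stable solution of \eqref{eq:main}. Let $\eta$ be a Lipschitz function with compact support in $\Omega$, and let $\psi\coloneqq\eta^2$. Then
\begin{equation}\label{eq:stab1}
 \int\mu G\,\eta^2\le\int\mu|\nabla\eta|_\nu^2
\end{equation}
and
\begin{equation}\label{eq:stab2}
 \int\mu\Big((n-p)\psi+x\cdot\nabla\psi-p(x\cdot\nu)\,\partial_\nu\psi\Big)\le\int\mu\,(x\cdot\nu)^2|\nabla\eta|_\nu^2 .
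\end{equation}
\end{theorem}

\begin{proof}
Let $\zeta\coloneqq\eta\chi_\delta$, which has compact support in $\Reg$. We test \eqref{eq:linearized} with $\zeta^2\partial_iu$, sum over $i$, and use the result to eliminate $f'(u)$ from $Q(|\nabla u|\zeta)$. We also have
\[
 \sum_iM\nabla\partial_iu\cdot\nabla\partial_iu-M\nabla|\nabla u|\cdot\nabla|\nabla u|=|\nabla u|^{p-2}\K_{-1/2}=\mu G .
\]
This leads to
\[
 0\le Q(|\nabla u|\zeta)=\int\mu|\nabla\zeta|_\nu^2-\int\mu G\zeta^2 .
\]
By Lemma~\ref{le:second} we may let $\delta\to0$, and \eqref{eq:stab1} follows.

Next let $c\coloneqq x\cdot\nabla u$. By \eqref{eq:linearized} and \eqref{eq:main},
\[
 \divg(M\nabla c)+f'(u)c=p\,\Delta_pu=-pf(u)\quad\text{in }\Reg .
\]
Testing with $c\zeta^2$ gives
\[
 0\le Q(c\zeta)=\int\mu\,(x\cdot\nu)^2|\nabla\zeta|_\nu^2+p\int f(u)\,c\,\zeta^2 .
\]
Since $c=0$ off $\Reg$, Lemma~\ref{le:second} lets us replace $\zeta$ by $\eta$ in this inequality. Finally, $pF(u)=(p-1)(P-\mu)$, so \eqref{eq:P} yields
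\[
 p\int f(u)\,c\,\psi=-p\int F(u)\divg(\psi x)=(p-1)\int\mu\divg(\psi x)-p\int\mu\,\Pi:\nabla(\psi x).
\]
By \eqref{eq:tangdiv}, this is the negative of the left-hand side of \eqref{eq:stab2}.
\end{proof}

The next statement is the only place where the upper bound on the dimension is used.

\begin{corollary}\label{co:monotone}
Assume \eqref{eq:range} and $n>p$. Let $u$ be a stable solution in $B_{2R}$, and let $0<r\le R$. Then
\begin{equation}\label{eq:monotone}
 \Phi(r)+\int_{B_R\setminus B_r}|x|^{p-n}\,\mu\left(\frac{x\cdot\nu}{|x|}\right)^4\le C(n,p)\,\Phi(2R).
\end{equation}
\end{corollary}

\begin{proof}
Write $a\coloneqq n-p$ and $y\coloneqq x\cdot\nu/|x|$. Let $\zeta\in C_c^\infty(B_{2R})$ be a cut-off function with $\zeta=1$ on $B_R$ and $|\nabla\zeta|\le2/R$. We apply \eqref{eq:stab2} with $\eta=\max\{|x|,r\}^{-a/2}\zeta$, and we consider the left integrand minus the right integrand.

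In $B_r$ this difference equals $ar^{-a}\mu$. In $B_{2R}\setminus B_R$ its absolute value is at most $CR^{-a}\mu$. In $B_R\setminus B_r$ it equals
\[
 a|x|^{-a}\mu\,y^2\left(p-\frac a4\left(1+(p-2)y^2\right)\right).
\]
If $p\ge2$, the last bracket is at least $p-\frac{a(p-1)}4>0$. If $p<2$, then $a\le4p$ and the bracket is at least $\frac{a(2-p)}4y^2$. In both cases the difference is at least $c(n,p)|x|^{-a}\mu y^4$ with $c(n,p)>0$.
\end{proof}

\section{Convergence to a Tangent Field}\label{s:tangent}

We will use the div--curl lemma of Murat and Tartar \cite{Murat,Tartar} in the following form. Suppose that $1$-forms $\tau_j\rightharpoonup\tau$ and $\tau_j'\rightharpoonup\tau'$ converge weakly in $L^2_\loc$, and that $d\tau_j$ and $d\tau_j'$ are bounded in $L^2_\loc$. Then $\tau_j\wedge\tau_j'\to\tau\wedge\tau'$ in the sense of distributions.

An index $j$ on $\mu,\nu,\Pi,G,\dots$ refers to the solution $u_j$.

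\begin{theorem}\label{th:compactness}
Let $n>p$. Let $u_j$ be a stable solution of $-\Delta_pu_j=f_j(u_j)$ in $B_{R_j}$, where $f_j\in C^1(\R)$ and $R_j\to\infty$. Assume that
\begin{enumerate}
 \item[(i)] $\mu_j\dif x$ converges weakly to a Radon measure $\bar\mu$ on $\R^n$ such that $\bar\mu(RS)=R^{n-p}\bar\mu(S)$ for all $R>0$ and all Borel sets $S$;
 \item[(ii)] $\mu_j\,(x\cdot\nu_j)^2\to0$ in $L^1_\loc(\Rpunct)$.
\end{enumerate}
Then $\bar\mu=(\tr T)^2\dif x$ for some tangent field $T$.
\end{theorem}

\begin{proof}
We pass to subsequences freely, and constants may depend on $\bar\mu(B_1)$. Below, $\psi$ denotes an arbitrary function in $C_c^\infty(\Rpunct)$.

By (i) we have $\bar\mu(\{0\})=0$ and
\begin{equation}\label{eq:homog}
 \int\big((n-p)\psi+x\cdot\nabla\psi\big)\dif\bar\mu=0 .
\end{equation}
By (i) and \eqref{eq:stab1}, for every $R>0$,
\begin{equation}\label{eq:Gbound}
 \limsup_{j\to\infty}\int_{B_R}\mu_jG_j\le CR^{n-p-2}.
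\end{equation}
We also record a consequence of (ii) and \eqref{eq:tangdiv}. If $0\le h_j\le2\mu_j$ and $h_j\dif x\rightharpoonup\bar h$, then
\begin{equation}\label{eq:limitdiv}
 \int h_j\,\Pi_j:\nabla(\psi x)\longrightarrow\int\big((n-1)\psi+x\cdot\nabla\psi\big)\dif\bar h .
\end{equation}

\smallskip\noindent
\emph{Step 1: the exponent $w=p$.} Choose primitives $F_j$ of $f_j$ so that $P_j=\mu_j+p'F_j(u_j)$ has mean zero on $B_1$. By \eqref{eq:P}, \eqref{eq:mixed}, \eqref{eq:Gbound}, and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Pbound}
 \limsup_{j\to\infty}\int_{B_R}|\nabla P_j|\le CR^{n-p-1}.
\end{equation}
Hence $P_j\to P$ in $L^1_\loc(\R^n)$ for some function $P$. We claim that $\bar\mu-P$ is constant.

Test \eqref{eq:P} with $\psi x$, pass to the limit by \eqref{eq:limitdiv}, and use \eqref{eq:homog} twice. This gives
\[
 \int P\divg(\psi x)\dif x=p'\int\big((n-1)\psi+x\cdot\nabla\psi\big)\dif\bar\mu=p\int\psi\dif\bar\mu=\int\divg(\psi x)\dif\bar\mu .
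\]
So the distribution $U\coloneqq\bar\mu-P$ satisfies $x\cdot\nabla U=0$ in $\Rpunct$, that is, it is $0$-homogeneous. For $X\in C_c^\infty(\Rpunct,\R^n)$ and $R>0$, this implies
\[
 R^n\langle U,\divg X\rangle=\int(\divg X)(x/R)\dif\bar\mu-R\int P\divg\big(X(x/R)\big)\dif x .
\]
By (i) and \eqref{eq:Pbound}, the right-hand side is $O(R^{n-p})$. Letting $R\to\infty$ we get $\nabla U=0$, which proves the claim.

After adding one and the same constant to all $F_j$, we may therefore assume that
\begin{equation}\label{eq:Pmu}
 P_j\to P\ \text{ in }L^1_\loc(\R^n),\qquad\bar\mu=P\dif x .
\end{equation}
In particular $P\ge0$, so the negative parts $P_j^-$ tend to zero in $L^1_\loc$.

\smallskip\noindent
\emph{Step 2: the exponent $w=1$.} We show that $\mu_j\to P$ strongly in $L^1_\loc(\Rpunct)$. Consider the discrepancy
\[
 D_j\coloneqq\mu_j-P_j=-p'F_j(u_j).
\]
It is bounded in $L^1_\loc$, and by \eqref{eq:Pmu} it tends to zero weakly in the sense of measures. Since $|D_j|=2D_j^+-D_j$, it is enough to prove that $D_j^+\to0$ in $L^1_\loc(\Rpunct)$.

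The point is that $D_j$ is a function of $u_j$, so it can serve as the weight in Lemma~\ref{le:identities}(c). The resulting quantity is a truncated form of the Modica--Mortola energy \cite{MoMo}. Let
\[
 g_j(t)\coloneqq\left(\big[(-p'F_j(t))^+\big]^{1/p'}-\frac1j\right)^+ ,
\]
which is locally Lipschitz, and let
\[
 \Theta_j\coloneqq\min\{g_j(u_j)|\nabla u_j|,\,2\mu_j\},\qquad E_j\coloneqq\{2\mu_j<g_j(u_j)|\nabla u_j|\}.
\]
We may assume that $\Theta_j\dif x\rightharpoonup\bar\Theta$, where $0\le\bar\Theta\le2\bar\mu$.

On $E_j$ we have $2|\nabla u_j|^{p-1}<(D_j^+)^{1/p'}$. Hence $D_j>2\mu_j$ there, and so $\mu_j<P_j^-$. Testing \eqref{eq:Theta} with $\psi x$ and writing $K\coloneqq\operatorname{supp}\psi$, we obtain
\[
\begin{split}
 \left|\int\Theta_j\,\Pi_j:\nabla(\psi x)\right|
 &\le C_\psi\int_K\mu_j|H_j||x\cdot\nu_j|+C_\psi\int_{K\cap E_j}\mu_j|k_j|\\
 &\le C_\psi\left(\int_K\mu_jG_j\right)^{\frac12}\left(\int_K\mu_j(x\cdot\nu_j)^2+P_j^-\right)^{\frac12}.
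\end{split}
\]
The right-hand side tends to zero by \eqref{eq:Gbound}, (ii), and Step 1. So \eqref{eq:limitdiv} gives
\[
 \int\big((n-1)\psi+x\cdot\nabla\psi\big)\dif\bar\Theta=0\qquad\text{for all }\psi .
\]
It follows that $R^{1-n}\int\psi(x/R)\dif\bar\Theta$ does not depend on $R$. On the other hand, this quantity is $O(R^{1-p})$, because $\bar\Theta\le2\bar\mu$. Since $p>1$, letting $R\to\infty$ shows that $\bar\Theta=0$ on $\Rpunct$. That is,
\begin{equation}\label{eq:Thetazero}
 \Theta_j\to0\quad\text{in }L^1_\loc(\Rpunct).
\end{equation}

At a point where $D_j>2P_j^-$, we have $\mu_j=D_j+P_j\ge D_j/2$, and hence $|\nabla u_j|\ge\frac12D_j^{1/p}$. At such a point, therefore, $\Theta_j\ge\frac12D_j-\frac1{2j}D_j^{1/p}$. Consequently, everywhere,
\[
 D_j^+\le2P_j^-+2\Theta_j+\frac1j\left(1+D_j^+\right).
\]
By Step 1 and \eqref{eq:Thetazero}, the right-hand side tends to zero in $L^1_\loc(\Rpunct)$.

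\smallskip\noindent
\emph{Step 3: convergence of the directions.} From now on all local spaces are taken on $\Rpunct$. Put
\[
 \sigma_j\coloneqq\mu_j^{1/2},\qquad\sigma\coloneqq P^{1/2},\qquad T_j\coloneqq\sigma_j\,\nu_j\otimes\nu_j .
\]
By Step 2, $\sigma_j\to\sigma$ strongly in $L^2_\loc$. We may assume that $T_j\rightharpoonup T$ weakly in $L^2_\loc$. The matrix $T$ is then symmetric and positive semidefinite, with $\tr T=\sigma$.

Let $\tau_j^l$ and $\tau^l$ be the $1$-forms dual to the $l$-th columns of $T_j$ and $T$. By Lemma~\ref{le:identities}(d) and \eqref{eq:Gbound}, the forms $d\tau_j^l$ are bounded in $L^2_\loc$. Since $\tau_j^l\wedge\tau_j^m=0$ for all $l,m$, the div--curl lemma gives $\tau^l\wedge\tau^m=0$. Thus $T$ has rank at most one a.e., and hence $|T|=\sigma$. As $|T_j|=\sigma_j\to\sigma$ in $L^2_\loc$, we conclude that
\begin{equation}\label{eq:strong}
 T_j\to T\quad\text{strongly in }L^2_\loc .
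\end{equation}

\smallskip\noindent
\emph{Step 4: the exponent $w=\frac p2$.} We prove that $T\in W^{1,2}_\loc$. By \eqref{eq:P}, we have $\nabla P_j=p'\sigma_jY_j$ with $Y_j\coloneqq\sigma_j(Z_p)_j$. The fields $Y_j$ are bounded in $L^2_\loc$, by \eqref{eq:mixed} and \eqref{eq:Gbound}. In the limit, $\nabla\sigma^2=p'\sigma Y$ for some $Y\in L^2_\loc$. Therefore
\[
 \left|\nabla\sqrt{\sigma^2+\varepsilon}\right|\le\frac{p'}2|Y|\qquad\text{for every }\varepsilon>0,
\]
and so $\sigma\in W^{1,2}_\loc$.

Next, Lemma~\ref{le:identities}(a) with $w=\frac p2$ states that
\[
 \divg(\sigma_jI-T_j)=\sigma_j(Z_{p/2})_j .
\]
The right-hand side is again bounded in $L^2_\loc$. Hence $\divg(\sigma I-T)\in L^2_\loc$, and thus $\divg T\in L^2_\loc$. By Step 3, also $d\tau^l\in L^2_\loc$ for each $l$. So every column of the symmetric matrix $T$ has divergence and curl in $L^2_\loc$, which implies $T\in W^{1,2}_\loc$.

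\smallskip\noindent
\emph{Step 5: $T$ is a tangent field.} The homogeneity in (T1) follows from (i) and \eqref{eq:Pmu}. The identity $Tx=0$ follows from (ii), because $|T_jx|^2=\mu_j(x\cdot\nu_j)^2$.

Identity \eqref{eq:P} can be written as $\nabla P_j=p'\divg(\sigma_j^2I-\sigma_jT_j)$. By \eqref{eq:strong} it passes to the limit, and becomes $\nabla\sigma^2=p'\divg(\sigma^2I-\sigma T)$. This is (T2).

Finally, fix $e\in\R^n$ and let $\tau_j,\tau$ be dual to $T_je,Te$. Then $\tau_j\to\tau$ strongly and $d\tau_j\rightharpoonup d\tau$ weakly in $L^2_\loc$. So the identity $\tau_j\wedge d\tau_j=0$ from Lemma~\ref{le:identities}(d) passes to the limit, which gives (T3).
\end{proof}

\section{Regularity --- proof of the main theorem}

If $u$ is a stable solution, then so is $\kappa\,u(x_0+rx)$ for all $\kappa,r>0$, with a different nonlinearity. The passage from $u$ to $u(r\,\cdot)$ changes $\Phi$ into $\Phi(r\,\cdot)$. We first prove the decay of $\Phi$.

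\begin{proposition}\label{pr:decay}
Assume \eqref{eq:range}, $n>p$, and $n\ge3$. Then there is $\theta=\theta(n,p)\in(0,\frac12)$ such that every stable solution in $B_1$, for any $f\in C^1(\R)$, satisfies $\Phi(\theta)\le\frac12\Phi(1)$.
\end{proposition}

\begin{proof}
Suppose not. Then there are stable solutions $u_j$ in $B_1$ and radii $\theta_j\to0$ such that $\Phi_j(1)=1$ and $\Phi_j(\theta_j)>\frac12$. Corollary~\ref{co:monotone} gives constants $c,C>0$ with
\[
 c\le\Phi_j(r)\le C\quad\text{for }2\theta_j\le r\le\tfrac12,
 \qquad
 \int_{B_{1/2}}|x|^{p-n}\mu_j\left(\frac{x\cdot\nu_j}{|x|}\right)^4\le C .
\]
The upper bound on $\Phi_j(r)$ holds for all $r\le\frac12$.

Since $\theta_j\to0$, we can choose $L_j\to\infty$ and integers $m_j\to\infty$ such that $B_{1/2}\setminus B_{2\theta_j}$ contains $m_j$ disjoint annuli of the form $\{r/L_j<|x|<rL_j\}$. One of them, say the one with $r=r_j$, contributes at most $C/m_j$ to the last integral.

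We replace $u_j$ by $u_j(r_j\,\cdot)$, which is a stable solution in $B_{L_j}$. By the Cauchy--Schwarz inequality, the new sequence satisfies condition (ii) of Theorem~\ref{th:compactness}. Along a subsequence, $\mu_j\dif x\rightharpoonup\lambda$ for a Radon measure $\lambda$ on $\R^n$ with
\[
 \lambda(\overline{B_1})\ge c,\qquad\lambda(B_R)\le CR^{n-p}\quad\text{for all }R>0 .
\]
In particular, $\lambda$ has no atom at the origin and does not vanish on $\Rpunct$.

One more rescaling will make the limit homogeneous. Let $0\le\psi\in C_c^\infty(\Rpunct)$. The function $\eta=\sqrt\psi$ is Lipschitz, so \eqref{eq:stab2} and (ii) give
\[
 \int\big((n-p)\psi+x\cdot\nabla\psi\big)\dif\lambda\le0 .
\]
Define $\lambda_R(S)\coloneqq R^{p-n}\lambda(RS)$. The last inequality, applied to $\psi(\cdot/R)$, says that $R\mapsto\int\psi\dif\lambda_R$ is nondecreasing. Moreover, $\lambda_R(B_s)\le Cs^{n-p}$ for all $R,s>0$. Hence, as $R\to\infty$, the measures $\lambda_R$ converge weakly on $\R^n$ to a measure $\bar\mu\ge\lambda$. Since the whole family converges, $\bar\mu$ is invariant under these rescalings.

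For each fixed $R$, the solutions $u_j(R\,\cdot)$ satisfy (ii), and their energy densities converge to $\lambda_R$. By a diagonal argument, there are $\rho_j\to\infty$ with $L_j/\rho_j\to\infty$ such that the solutions $u_j(\rho_j\,\cdot)$ satisfy both (i) and (ii), with limit $\bar\mu$.

By Theorem~\ref{th:compactness}, $\bar\mu=(\tr T)^2\dif x$ for a tangent field $T$. By Theorem~\ref{th:bochner}, $T=0$. This contradicts $\bar\mu\ge\lambda\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
A stable solution remains stable when we regard it as a function of additional variables. Indeed, it suffices to apply \eqref{eq:stable} on each slice and integrate. The estimate \eqref{eq:estimate} in the larger dimension implies it in the original one. We may therefore assume that $n$ is the largest integer satisfying \eqref{eq:range}. Since $\frac{4p}{p-1}>4$ and $5p>5$, we then have $n>p$ and $n\ge3$.

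Let $\theta$ be as in Proposition~\ref{pr:decay}, and choose $\alpha\in(0,1)$ with $\theta^{p\alpha}\ge\frac12$. Applying the proposition in the balls $B_{\theta^m/4}(x_0)$, $m=0,1,2,\dots$, we obtain
\[
 \int_{B_r(x_0)}|\nabla u|^p\le Cr^{n-p+p\alpha}\int_{B_1}|\nabla u|^p
 \qquad\text{for all }x_0\in B_{3/4},\ \ 0<r\le\tfrac14 .
\]
Morrey's Dirichlet growth theorem now gives \eqref{eq:estimate}. The $L^\infty$ bound follows, because $\|u\|_{L^\infty(B_{1/2})}\le C\|u\|_{L^p(B_{1/2})}+[u]_{C^{0,\alpha}(B_{1/2})}$.
\end{proof}

\end{document}
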